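# An Anosov flow with an invariant submanifold that is not Anosov

Claude

*Autonomous unpublished manuscript*

## Preface

We construct a smooth Anosov flow on a closed manifold, together with a closed, connected, invariant submanifold on which the flow is not Anosov. The question whether every subsystem of an Anosov system is again Anosov goes back to Hirsch (1970). Our example answers it negatively for flows.

Section 1 describes the problem and states the result. Section 2 gives a criterion for hyperbolicity of linear flows. Section 3 builds two structures on a right-angled reflection group, and Section 4 assembles them into the example. Section 5 collects consequences. The appendix proves an arithmetic statement on which the construction depends.

## 1 Introduction

### 1.1 Invariant submanifolds of hyperbolic systems

Let $M$ be a closed submanifold of $Q$, invariant under a flow $\Phi^t$. The theory of normal hyperbolicity starts from an invariant splitting of $T_MQ$ that is adapted to $M$. It concludes that $M$ persists under perturbation and is the only invariant manifold of its kind in a neighborhood. See Fenichel [Fe] and Hirsch, Pugh and Shub [HPS], and Eldering [El] for the noncompact case.

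There is a second source of persistence. Suppose that the ambient flow is Anosov, with generator $V$ and splitting
$$TQ=E^s\oplus\mathbb RV\oplus E^u .$$
By structural stability, every closed invariant submanifold $M$ then persists as a topological manifold. Here nothing has been assumed about the position of $TM$ relative to the splitting. The basic question is whether the splitting is automatically adapted to $M$:
$$TM=(TM\cap E^s)\oplus\mathbb RV\oplus(TM\cap E^u)\;? \tag{1.1}$$
Equivalently, is $\Phi^t|_M$ an Anosov flow? Along a single orbit, (1.1) can fail.

**Example 1.1 (The linear model).** The system
$$\dot y_1=\tanh(t)\,y_1+y_2,\qquad \dot y_2=-\tanh(t)\,y_2$$
has the solutions $(a\cosh t+b\sinh t,\ b/\cosh t)$. They decay in forward time if $a=-b$ and in backward time if $a=b$, so the system is hyperbolic. The line $y_2=0$ is invariant, but its nonzero solutions grow in both time directions.

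The difficulty is to realize this behavior when both $M$ and $Q$ are closed and all of $Q$ is hyperbolic.

### 1.2 Historical overview

Hirsch [Hi] asked whether a diffeomorphism is Anosov on each closed submanifold that is a hyperbolic set. Mañé [M1] characterized such restrictions as the quasi-Anosov diffeomorphisms, those for which no nonzero tangent vector has a bounded orbit. He also showed that the restriction is Anosov exactly when the submanifold is an isolated invariant set.

Franks and Robinson [FR] found a quasi-Anosov diffeomorphism that is not Anosov, and Robinson [Ro] found such a flow. These examples do not come with an Anosov ambient system: Mañé's embedding gives hyperbolicity only along the submanifold.

Inside Anosov systems the known answers are positive. Franks [Fr] and Mañé [M2] studied invariant sets in tori. Zeghib [Ze] proved that subsystems are Anosov for a class of Anosov systems that includes all known Anosov diffeomorphisms. See also the account in [FH].

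We use several existing constructions.

- The base of our example is a non-transitive flow made by the surgery of Franks and Williams [FW]; compare [BBY].
- Anosov flows on torus bundles over Anosov flows originate with Tomter [To], and were studied systematically in [BBGH]. Zhang [Zh] obtains hyperbolicity in the fibers from quasi-geodesic orbits and an integral representation, as we do for one of our two representations.
- Transversely affine structures on the complement of finitely many closed orbits appear in the work of Fried [Fd] and Ghys [Gh] on Birkhoff sections. We construct ours by Patterson's method [Pa].

The new ingredients are an arithmetic choice of the affine structure and its combination with a second, slower representation.

### 1.3 Problem statement and results

**Theorem 1.2 (A non-Anosov subsystem of an Anosov flow).** *There exist a $C^\infty$ Anosov flow $\Phi^t$ on a closed connected manifold $Q$ and a closed connected invariant $C^\infty$ submanifold $M\subset Q$ such that $\Phi^t|_M$ has two hyperbolic periodic orbits whose stable manifolds have different dimensions. In particular, $\Phi^t|_M$ is not Anosov.*

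**Remark 1.3.**

1. The flow on $M$ is quasi-Anosov. It is not even orbit equivalent to an Anosov flow, since the dimensions of stable manifolds are topological invariants.
2. The submanifold $M$ is not isolated, and $\Phi^t$ has a smooth factor that is not Anosov; see Section 5.
3. The flow $\Phi^t$ is not transitive, and $\dim Q$ is very large. We do not settle the question for transitive flows or for diffeomorphisms.

### 1.4 Outline of the proof

The manifold $Q$ is a flat torus bundle over a closed 3-manifold $X$, and $M$ is a bundle of subtori. The flow on $X$ runs from a repeller to an attractor, both derived from a geodesic flow.

Near the attractor, a transversely affine structure on the weak stable foliation gives an upper triangular representation $A$ that behaves like Example 1.1. To act on a torus, $A$ must have algebraic integer entries, and then all its Galois conjugates act as well. We have no geometric control over most of these.

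We therefore take the tensor product with an integral representation $\sigma$ that is hyperbolic by itself, and we arrange a spectral gap. Each conjugate of $A$ is either geometric and faster than $\sigma$, or slower than $\sigma$. In both cases the faster factor determines the stable bundle. Conjugates of the first kind produce the change of dimension in Theorem 1.2.

### 1.5 Notation

The letters $c,C$ denote positive constants that may change from line to line. Vector bundles over compact spaces carry arbitrary continuous norms. For a module $Y$ we write $Y^2=Y\oplus Y$.

## 2 Linear flows

Let $\Psi^t$ be a linear flow on a real or complex vector bundle $E$, covering a flow on a closed manifold $X$. It is *hyperbolic* if there is a continuous invariant splitting $E=E^s\oplus E^u$ with
$$\|\Psi^t|_{E^s}\|\le Ce^{-ct},\qquad \|\Psi^{-t}|_{E^u}\|\le Ce^{-ct}\qquad(t\ge0). \tag{2.1}$$
A real bundle is hyperbolic if its complexification is. A nonsingular vector field $v$ is Anosov if and only if the induced linear flow on $TX/\mathbb Rv$ is hyperbolic [Do].

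**Theorem 2.1 (Sacker–Sell [SS], Selgrade [Se]).** *Suppose that no nonzero vector of $E$ has a bounded orbit. Then the sets $E^s$ and $E^u$ of vectors with bounded forward, respectively backward, orbit are closed in $E$ and satisfy (2.1).*

**Definition 2.2 (Stable bundle).** Let $P$ be compact and forward invariant. A continuous, forward invariant subbundle $S\subset E|_P$ is a *stable bundle* if
$$\|\Psi^t|_S\|\le Ce^{-ct},\qquad \|(\Psi^t|_{E/S})^{-1}\|\le Ce^{-ct}\qquad(t\ge0).$$
It then consists exactly of the vectors with bounded forward orbit.

**Lemma 2.3 (Gluing).** *Let $X$ be the union of compact connected submanifolds $P_+$ and $P_-$ that meet along their common boundary, which the flow crosses transversally into $P_+$. Let $S$ be a stable bundle over $P_+$, and let $U$ be a stable bundle for the reversed flow over $P_-$. If $E=S\oplus U$ over the boundary, then $E$ is hyperbolic.*

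*Proof.* Let $\Lambda_\pm$ be the maximal invariant set in $P_\pm$. Over $\Lambda_+$, a high iterate of the graph transform contracts the affine space of continuous complements of $S$. Its fixed point is an invariant complement, isomorphic to $E/S$. Thus $E$ is hyperbolic over $\Lambda_+$, and likewise over $\Lambda_-$.

Every other orbit crosses the boundary, where $E^s=S$ and $E^u=U$. Hence $E_x=E^s_x\oplus E^u_x$ for all $x$, and Theorem 2.1 applies. Since $E^s$ and $E^u$ are closed, their fiber dimensions are upper semicontinuous. These dimensions have constant sum, so they are constant, and $E^s,E^u$ are continuous subbundles. ∎

## 3 A right-angled reflection group

### 3.1 The polygon and its weights

For $\lambda=(\lambda_i)_{i\in\mathbb Z/n}$ put
$$F(\lambda)=\sum_{i\in\mathbb Z/n}\frac{\lambda_i}{(1+\lambda_i)(1+\lambda_{i+1})}.$$

**Proposition 3.1 (Choice of weights).** *There exist an odd $n\ge11$, a set $I\subset\mathbb Z/n$ whose elements have pairwise cyclic distance at least $5$, and algebraic units $\lambda_i\in(0,1/30)$ with $F(\lambda)=1$, such that every embedding $\tau\colon\mathbb Q(\lambda)\to\mathbb C$ is of one of two kinds:*

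1. *$\tau\lambda_i\in(0,1/30)$ for all $i$;*
2. *$\big|\log|\tau\lambda_i|\big|$ is at most $\log9$ for $i\in I$, and at most $1/100$ for $i\notin I$.*

The proof is in Appendix A. We fix these data.

Let $\Delta\subset\mathbb H^2$ be the regular right-angled $n$-gon, with sides labeled by $\mathbb Z/n$. Let $W$ be the group generated by the reflections $r_i$ in the sides. The tiles $w\Delta$ are *chambers*, and the lines of the tiling are *walls*. All sides on one wall have the same label.

We use the standard theory of Coxeter groups [Da]. In particular, a gallery of chambers spells a reduced word exactly when it crosses no wall twice. For a reduced word $w=r_{i_1}\cdots r_{i_m}$ put
$$|w|=m,\qquad |w|_I=\#\{j:i_j\in I\},\qquad \lambda_w=\lambda_{i_1}\cdots\lambda_{i_m}.$$

### 3.2 An integral representation with controlled rates

Define a symmetric form on $\mathbb R^n$, with basis $(e_i)$, as follows.

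| cyclic distance of $i,j$ | 0 | 1 | 2 | 3 | 4 | $\ge5$ |
|---|---|---|---|---|---|---|
| $\langle e_i,e_j\rangle$ | 2 | 0 | −4 | −8 | −11 | −12 |

Adding $12$ to these numbers gives the autocorrelation of the sequence $(1,2,2,2,1)$. The eigenvalues of this circulant matrix are therefore $64-12n$ and
$$|(1+\zeta)(1+\zeta+\zeta^2+\zeta^3)|^2,\qquad \zeta^n=1,\ \zeta\ne1.$$
Since $n$ is odd, the form has signature $(n-1,1)$.

Let $o$ be the positive multiple of $\sum e_i$ with $\langle o,o\rangle=-1$. Then $\langle o,e_i\rangle=-\sqrt{12-64/n}$. Let $\mathbf H$ be the hyperbolic space formed by the sheet of the hyperboloid through $o$.

The hyperplanes $e_i^\perp$ and $e_{i+1}^\perp$ are orthogonal. Any other two are disjoint in $\mathbf H$, and their distance has hyperbolic cosine $|\langle e_i,e_j\rangle|/2\ge2$. By the theory of hyperbolic reflection groups [Vi], the formula $r_ix=x-\langle x,e_i\rangle e_i$ defines a faithful discrete action of $W$ on $\mathbf H$, with fundamental chamber
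$$\Delta'=\{x:\langle x,e_i\rangle\le0\text{ for all }i\}.$$
Walls and chambers in $\mathbf H$ correspond to those in $\mathbb H^2$, with the same crossing and separation relations.

**Lemma 3.2 (Distance estimates).** *For $w\in W$ and $d=\operatorname{dist}(o,wo)$,*
$$d\le|w|\log26,\qquad d\ge\big(\tfrac12|w|-1\big)\log3,\qquad d\ge(|w|_I-1)\log11.$$

*Proof.* The first estimate follows from $\cosh\operatorname{dist}(o,r_io)=1+\langle o,e_i\rangle^2<13$.

Let $\cosh\delta=2$, so that $e^\delta=2+\sqrt3$. For the wall $Z=e_i^\perp$, let $N(Z)$ be the union of the chambers $w\Delta'$ with $w$ in the subgroup generated by $r_{i-1},r_i,r_{i+1}$. This subgroup is the stabilizer of $Z$. Define $N(Z)$ for the other walls by equivariance.

The boundary of $N(Z)$ consists of faces with labels other than $i,i\pm1$. Hence $N(Z)$ contains the $\delta$-neighborhood of $Z$. Any other wall that meets the interior of $N(Z)$ crosses $Z$. So disjoint walls are at distance at least $\delta>\log3$.

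The geodesic from $o$ to $wo$ crosses $|w|$ walls. No three walls cross pairwise, because this is impossible in $\mathbb H^2$. Any three consecutive crossings thus span a length of at least $\delta$, which gives the second estimate.

Now let $Z\ne Z'$ have labels in $I$. If $N(Z)$ and $N(Z')$ share a chamber, then $Z$ and $Z'$ carry two of its faces, and $\cosh\operatorname{dist}(Z,Z')=6$. Otherwise $\operatorname{dist}(Z,Z')\ge2\delta$. In both cases the distance exceeds $\log11$. This gives the third estimate. ∎

The orbit map $W\to\mathbf H$ is thus a quasi-isometric embedding. It induces a continuous equivariant injection $\partial\mathbb H^2\to\partial\mathbf H$. We represent the image of $\xi$ by a null vector $\nu(\xi)$ in the closure of the cone over $\mathbf H$, defined up to a positive factor.

If $|wr_i|>|w|$, then $we_i$ has nonnegative coordinates [Ka, Lemma 3.11]. Since $wr_io=wo-\langle o,e_i\rangle we_i$, induction shows that every $wo$ has nonnegative coordinates. Consequently
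$$\nu(\xi)\text{ has nonnegative coordinates in the basis }(e_i). \tag{3.1}$$

Let $\mathrm{Cl}$ be the real Clifford algebra with relations $xy+yx=\langle x,y\rangle$. Then $e_i^2=1$ and $r_ix=-e_ixe_i$. The form is integral, so the subring $\mathrm{Cl}_{\mathbb Z}$ generated by the $e_i$ is a lattice in $\mathrm{Cl}$.

The products of an even number of the $e_i$ form a subgroup of the spin group. It maps onto the even subgroup of $W$, with kernel in $\{\pm1\}$. By Selberg's lemma it has a torsion-free subgroup $\Gamma$ of finite index, which we identify with its image in $W$. Then $\Sigma=\Gamma\backslash\mathbb H^2$ is a closed oriented surface, and left multiplication defines
$$\sigma\colon\Gamma\to GL(\mathrm{Cl}_{\mathbb Z}).$$

Let $\nu,\nu'$ be null vectors with $\langle\nu,\nu'\rangle=1$. Then $\nu\nu'$ and $\nu'\nu$ are complementary idempotents, so $\mathrm{Cl}=\nu\mathrm{Cl}\oplus\nu'\mathrm{Cl}$. The space $\nu\mathrm{Cl}$ has half the dimension of $\mathrm{Cl}$, and is the kernel of left multiplication by $\nu$. The spin element
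$$a_d=e^{d/2}\nu\nu'+e^{-d/2}\nu'\nu \tag{3.2}$$
covers the translation by $d$ toward $\nu$ along the geodesic determined by $\nu,\nu'$. It acts on the two summands by $e^{d/2}$ and $e^{-d/2}$.

**Lemma 3.3 (Growth of $\sigma$).** *Let $\gamma\in\Gamma$ and $d=\operatorname{dist}(o,\gamma o)$. Suppose that $\gamma o$ lies within distance $B$ of the ray from $o$ to $\nu$. Then $\|\sigma(\gamma)^{\pm1}\|\le Ce^{d/2}$. Moreover, $\sigma(\gamma)^{-1}$ has norm at most $Ce^{-d/2}$ on $\nu\mathrm{Cl}$, and it expands $\mathrm{Cl}/\nu\mathrm{Cl}$ by at least $ce^{d/2}$. The constants depend only on $B$.*

*Proof.* Take $a_d$ along this ray, and write $\gamma=a_db$. Then $b$ moves $o$ by at most $2B$, so it lies in a compact subset of the spin group. The geodesics through $o$ form a compact family, so the angle between $\nu\mathrm{Cl}$ and $\nu'\mathrm{Cl}$ is bounded below. Now use (3.2). ∎

### 3.3 Measures on the circle

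In this subsection $\lambda\in(0,1)^n$ is any solution of $F(\lambda)=1$. Put $m_i=\lambda_i/(1+\lambda_i)$, so that
$$F=\sum m_i-\sum m_im_{i+1}.$$
Let $H_i$ be the open half-plane beyond side $i$ of $\Delta$, and let $\partial H_i$ be its open arc at infinity. These arcs cover the circle.

**Lemma 3.4 (Conformal measure).** *There is a probability measure $\mu$ on $\partial\mathbb H^2$, without atoms and of full support, such that $\mu=\lambda_i(r_i)_*\mu$ on $\partial H_i$. The endpoints of the $n$ walls of $\Delta$ cut the circle into arcs of masses*
$$m_im_{i+1}\qquad\text{and}\qquad m_i(1-m_{i-1}-m_{i+1}). \tag{3.3}$$

*Proof.* Let $p$ be the center of $\Delta$. The series $G(\beta)=\sum_w\lambda_w^\beta$ converges for large $\beta$. Whenever it converges, put $\mu_\beta=G(\beta)^{-1}\sum_w\lambda_w^\beta\delta_{wp}$. Then
$$\mu_\beta=\lambda_i^\beta(r_i)_*\mu_\beta\quad\text{on }H_i. \tag{3.4}$$
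It follows that $\mu_\beta(H_i)=\lambda_i^\beta/(1+\lambda_i^\beta)$. Comparing the four quadrants at a vertex gives $\mu_\beta(H_i\cap H_{i+1})=\mu_\beta(H_i)\mu_\beta(H_{i+1})$. The other pairs of half-planes are disjoint, and $\Delta$ is the only chamber outside all of them. Inclusion–exclusion yields
$$1/G(\beta)=1-F(\lambda^\beta),$$
a case of Steinberg's formula for growth series.

The function $F$ is strictly increasing in each $m_i$ when all $m_i<1/2$. So the right-hand side is positive for $\beta>1$ and vanishes at $\beta=1$. By Landau's theorem, a Dirichlet series with positive terms is singular at its abscissa of convergence. Hence $G(\beta)$ converges for $\beta>1$, and tends to infinity as $\beta\downarrow1$.

Let $\mu$ be a weak limit of $\mu_\beta$ on the closed disk as $\beta\downarrow1$. It is carried by the circle, and (3.4) gives the stated relation.

Given $\xi$, choose a gallery from $\Delta$ that at each step enters a half-plane with $\xi$ in its open arc. The first $j$ of these half-planes, with their arcs, intersect in an open neighborhood of $\xi$. Applying the translates of (3.4) in turn shows that this neighborhood has $\mu_\beta$-mass at most $(\max\lambda_i)^j$. Thus $\mu$ has no atoms.

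It follows that $\mu$ is quasi-invariant under $W$. Since $W$ acts minimally on the circle, $\mu$ has full support. The computation of masses above also applies to $\mu$, and gives (3.3). ∎

For the chamber $w\Delta$ put $\mu_{w\Delta}=w_*\mu$. If chambers $\Delta_1,\Delta_2$ meet along a wall with label $i$, then
$$\mu_{\Delta_1}=\lambda_i\,\mu_{\Delta_2}\quad\text{on the arc on the side of }\Delta_2. \tag{3.5}$$

## 4 Construction of the flow

### 4.1 Preparation of the base

For a unit tangent vector of $\mathbb H^2$, let $\xi$ be its forward endpoint. The level sets of $\xi$ define the weak stable foliation $\mathcal F$ of $T^1\Sigma$. The vectors tangent to walls form finitely many closed orbits of the geodesic flow of $\Sigma$.

Near one such orbit, use the upper half-plane with the wall as the upward imaginary axis. For a vector with base point $z$, forward endpoint $\xi$ and backward endpoint $\xi'$, put
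$$\theta=\log|z|,\qquad x=e^\theta/\xi,\qquad y=e^{-\theta}\xi',\qquad \rho=\sqrt{x^2+y^2}.$$
Then $(x,y,\theta)$, with $\theta$ periodic, are smooth coordinates on a tube around the orbit. The equation $|z|^2-(\xi+\xi')\operatorname{Re}z+\xi\xi'=0$ of the geodesic becomes
$$(1+xy)\operatorname{Re}z=e^\theta(x+y). \tag{4.1}$$
Multiply the geodesic vector field by a positive function $h$, so that in the tubes the result is
$$v_0=x\partial_x-y\partial_y+\partial_\theta .$$
On the core orbits $h=1$.

We need an area form on the leaves of $\mathcal F$ for which $v_0$ has negative divergence, and which is a constant multiple of $dy\,d\theta$ near each core. Let $\omega_0$ be the hyperbolic area divided by $h$. For this form the divergence is $-h$.

In a tube write $\omega_0=Ce^f\,dy\,d\theta$. Then $v_0f=1-h$, so $f$ is constant on the core, and we may assume that it vanishes there. Thus $f$ and $v_0f$ are $O(\rho)$, while $|v_0\rho|\le\rho$. Multiplying $\omega_0$ by $e^{-\chi(\rho/\varepsilon_1)f}$, with $\chi$ a cut-off function, changes the divergence by $O(\varepsilon_1)$. For small $\varepsilon_1$ this gives the required form.

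Take $\varepsilon\ll\varepsilon_1$. Let $b(\rho)$ be smooth and nonincreasing, equal to $3/2$ near $0$ and to $0$ for $\rho\ge\varepsilon$. Require $b'(\rho_0)<0$ at the point $\rho_0$ where $b=1$. Define
$$v=v_0+b(\rho)\,y\,\partial_y$$
in the tubes, and $v=v_0$ elsewhere.

Choose $\varepsilon_0>0$ with $b=3/2$ on $[0,2\varepsilon_0]$. Let $P$ be the complement in $T^1\Sigma$ of the tubes $\rho<\varepsilon_0$. It is connected, and $v$ points into $P$ along $\partial P$.

**Lemma 4.1 (The flow on $P$).** *For small $\varepsilon$ the following hold.*

1. *Along an orbit in $P$, lifted to $T^1\mathbb H^2$, the point $\xi$ is constant. The base point crosses walls transversally, always into a half-plane with $\xi$ in its open arc. The walls crossed during time $t$ spell a reduced word $w$ with $|w|\ge ct-C$.*
2. *$T\mathcal F/\mathbb Rv$ is a stable bundle in $TP/\mathbb Rv$.*

*Proof.* (1) The function $xe^{-\theta}=1/\xi$ is constant along $v$. The statement on crossings is clear outside the tubes.

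By (4.1), the wall of a tube is given by $x+y=0$. There $v(x+y)=(2-b)x$, which has the sign of $\xi$. The other walls met by the tube are orthogonal to that wall. For these the statement holds because $v-v_0=O(\varepsilon)$.

Hence no wall is crossed twice. Since $v-v_0=O(\varepsilon)$, the Busemann function of $\xi$ decreases at a definite rate. This gives $|w|\ge ct-C$.

(2) Measure $TP/T\mathcal F$ by the size of $d\xi$ in the visual metric from the base point. This size grows exponentially, by the decrease of the Busemann function.

The action on $T\mathcal F/\mathbb Rv$ is measured by the leafwise divergence of $v$. Outside the tubes $\rho\le\varepsilon$ the divergence is negative. Inside them it equals
$$b-1+b'(\rho)\,y^2/\rho .$$
This is negative unless $\rho<\rho_0$ or $(x,y)=(\pm\rho_0,0)$. Since $\rho\dot\rho=x^2+(b-1)y^2$, the backward orbits of these exceptional points converge to a core.

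The divergence is therefore negative on the maximal invariant set in $P$, and on a compact neighborhood of that set. All orbits of $P$ enter this neighborhood after a bounded time and stay there. So $T\mathcal F/\mathbb Rv$ contracts exponentially. ∎

On a boundary torus write $(x,y)=\varepsilon_0(\cos\alpha,\sin\alpha)$. Let $P_+$ be $P$ with the field $v$, and let $P_-$ be a copy of $P$ with the field $-v$. On each torus, glue
$$(\alpha,\theta)\in\partial P_+\quad\text{to}\quad(\alpha+\pi/2,\theta)\in\partial P_-, \tag{4.2}$$
using the flow to define collars. We obtain a closed connected manifold $X$ with a smooth vector field, again called $v$.

On the boundary, $\mathcal F$ is the kernel of $\sin\alpha\,d\alpha+\cos\alpha\,d\theta$. Its copy from $P_-$ is the kernel of $\cos\alpha\,d\alpha-\sin\alpha\,d\theta$. These are transverse, so $v$ is Anosov by Lemma 2.3.

### 4.2 The flat bundle

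Let $\lambda$ be as in Section 3.3, and put $\kappa=\prod(1+\lambda_i)$. A *chart* of a chamber $\Delta_1$ is a local primitive of $\kappa\mu_{\Delta_1}$ on the oriented circle, obtained by integrating from an endpoint of one of the $n$ walls of $\Delta_1$. Through $\xi$, we regard it as a function of unit vectors based in or near $\Delta_1$.

By (3.3), two charts of one chamber differ by an integer polynomial in $\lambda$. In the situation of (3.5), integration from an endpoint of the common wall gives charts with $D_1=\lambda_iD_2$. A vector in $P$ is tangent to no wall. Near it, the charts of all chambers containing its base point are therefore affine functions of one another.

The system of charts is $\Gamma$-invariant. Continuation of one chart gives a continuous function $D$ on the universal cover $\widetilde P$, with
$$D\circ g=\psi(g)D+\beta(g),\qquad g\in\pi_1P.$$
Locally $D$ is a strictly increasing function of $\xi$. In particular it is constant along orbits. The number $\psi(g)$ is a Laurent monomial in $\lambda$, and $\beta(g)$ is an integer Laurent polynomial in $\lambda$. These expressions are read off from the combinatorics of a loop, so they are the same for all solutions $\lambda$.

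Now take $\lambda$ from Proposition 3.1. Let $K$ be the field generated by the numbers $\sqrt{\lambda_i}$, and let $\mathcal O$ be its ring of integers. Define
$$A(g)=\psi(g)^{-1/2}\begin{pmatrix}\psi(g)&\beta(g)\\0&1\end{pmatrix}\in SL_2(\mathcal O).$$
This representation preserves $\ell=\mathcal O\times0$.

We classify embeddings $\tau$ of $K$ by their restrictions to $\mathbb Q(\lambda)$. The inclusion $K\subset\mathbb R$ is of the first kind. If $\tau$ is of the first kind, then $\tau\lambda$ is again a positive solution of $F=1$. Up to a sign character, $\tau A$ is then the representation constructed from $\tau\lambda$. We write $D_\tau$ for the corresponding function on $\widetilde P$.

Pull $\sigma$ back along $\pi_1P\to\Gamma$. Let $\pi_1P$ act by $(\sigma\oplus\sigma)\otimes(A\oplus A)$ on the lattices
$$L=\mathrm{Cl}_{\mathbb Z}^2\otimes_{\mathbb Z}(\mathcal O^2)^2,\qquad L_0=\mathrm{Cl}_{\mathbb Z}^2\otimes_{\mathbb Z}\ell^2 .$$
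As an abelian group, $L_0$ is a direct summand of $L$. The doubling of both factors will be used in Section 4.4.

Let $E$ be the flat bundle over $P$ with fiber $L\otimes\mathbb C$. Parallel transport along orbits defines its linear flow. It splits as $E=\bigoplus_\tau E_\tau$, where $E_\tau$ has fiber $\mathrm{Cl}^2\otimes_{\mathbb R}(\mathbb C^2)^2$ and holonomy $(\sigma\oplus\sigma)\otimes(\tau A\oplus\tau A)$.

### 4.3 Growth estimates

**Proposition 4.2 (The stable bundle).** *Each $E_\tau$ has a stable bundle $S_\tau$ over $P$. On $\widetilde P$ it is given by*
$$S_\tau=\begin{cases}\mathrm{Cl}^2\otimes\big(\mathbb C\cdot(D_\tau,1)\big)^2&\text{if $\tau$ is of the first kind,}\\[2pt] \big(\nu(\xi)\mathrm{Cl}\big)^2\otimes(\mathbb C^2)^2&\text{if $\tau$ is of the second kind.}\end{cases}$$

*Proof.* These families are continuous, equivariant and constant along orbits. It remains to prove the estimates. By continuity it suffices to consider orbit segments whose ends are not based on walls. Let such a segment cross the word $w$, and put $d=\operatorname{dist}(o,wo)$. By Lemmas 3.2 and 4.1, both $|w|$ and $d$ grow at least linearly with the duration.

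*Transport for $\sigma$.* Lift the segment to $T^1\mathbb H^2$ so that it starts in a fixed compact fundamental set for $\Gamma$ and ends in the translate by $\gamma$. Up to bounded changes of norm, the transport is $\sigma(\gamma)^{-1}$. Also $\operatorname{dist}(o,\gamma o)=d+O(1)$.

Continue the gallery of the segment along a ray in $\mathbb H^2$ to $\xi$. By Lemma 4.1, the resulting gallery crosses no wall twice. Its image in $\mathbf H$ is thus a uniform quasi-geodesic ending at $\nu(\xi)$. By the Morse lemma, Lemma 3.3 applies with $\nu=\nu(\xi)$ and a uniform $B$.

*Transport for $\tau A$.* The vector $(1,0)$ in a chart gives a frame of the invariant line that depends only on the chamber. By (3.5), crossing a wall with label $i$ multiplies the coordinate in this frame by $\tau(\lambda_i^{-1/2})$. Up to bounded factors, the transport therefore has size
$$|\tau\lambda_w|^{-1/2}\ \text{ on the invariant line},\qquad |\tau\lambda_w|^{1/2}\ \text{ on the quotient}. \tag{4.3}$$

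*The first kind.* The line $\mathbb C\cdot(D_\tau,1)$ is a continuous complement of the invariant line, and is preserved by the flow. By (4.3) and Lemma 3.3, the transport on $S_\tau$ and the inverse transport on $E_\tau/S_\tau$ both have norm at most
$$Ce^{d/2}(\tau\lambda_w)^{1/2}\le C\,(26/30)^{|w|/2}.$$

*The second kind.* Proposition 3.1 and Lemma 3.2 give
$$\big|\log|\tau\lambda_w|\big|\le|w|_I\log9+\frac{|w|}{100}\le\Big(\frac{\log9}{\log11}+\frac1{50\log3}\Big)d+C\le0.95\,d+C.$$
The invariant line of $\tau A$ defines an invariant subbundle of $S_\tau$. On this subbundle and on its quotient, the transport has norm at most $Ce^{-d/2+0.475d}$. By variation of constants, an extension of two exponentially contracting linear flows is exponentially contracting. So $S_\tau$ contracts exponentially. The same argument applies to the inverse transport on $E_\tau/S_\tau$. ∎

We put $S=\bigoplus_\tau S_\tau$.

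### 4.4 Transversality

Fix a boundary torus $T$ of $P$, and pull everything back to its universal cover, the $(\alpha,\theta)$-plane. There $E$ is trivial, and $S(\alpha,\theta)$ is a subspace of $L\otimes\mathbb C$.

**Proposition 4.3 (Gluing automorphism).** *There is an automorphism $J$ of $L$ that preserves $L_0$, commutes with the holonomy of $T$, and satisfies*
$$S(\alpha,\theta)\oplus J\,S(\alpha+\pi/2,\theta)=L\otimes\mathbb C\qquad\text{for all }\alpha,\theta .$$

*Proof.* For an endomorphism $Z$ of a module $Y$ and a scalar $q$, define an automorphism of $Y^2$ by
$$J(Z,q)=\begin{pmatrix}1&Z\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-qZ&1\end{pmatrix}.$$
Suppose that $Y=Y_1\oplus Y_2$ is a vector space, and that $Z$ acts on the summands by scalars $-\vartheta$ and $\vartheta$. Let $u,u'\colon Y_1\to Y_2$ be linear. Then $J(Z,q)$ maps $(\operatorname{graph}u')^2$ to the graph of $u'\otimes R$, where
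$$R=J(\vartheta,q)J(-\vartheta,q)^{-1},\qquad\det R=1,\qquad\operatorname{tr}R=2-4q\vartheta^2 .$$
This image is complementary to $(\operatorname{graph}u)^2$ provided that
$$u-\zeta u'\ \text{ is invertible for each eigenvalue }\zeta\text{ of }R. \tag{4.4}$$

Let $g\in\pi_1T$ be the loop in the $\theta$-direction. Define
$$J=J\big(\sigma(g)-\sigma(g)^{-1},\,1\big)\otimes J\big(A(g)-A(g)^{-1},\,\lambda_0^j\big),$$
with a large integer $j$. This is an $\mathcal O$-linear automorphism of $L$, and it preserves $L_0$. It commutes with the holonomy because $\pi_1T$ is abelian.

We check transversality in each $E_\tau$. By Proposition 4.2, only one of the two tensor factors of $J$ matters in each case. We shall use that $\cos\alpha$ and $\cos(\alpha+\pi/2)$ never vanish together.

*The first kind.* Along the loop $\alpha=\pi/2$, the point $\xi$ is constant. This loop crosses only walls orthogonal to the wall of the tube, always toward $\xi$. So $\tau\psi(g)^{\pm1}$ is a nonempty product of weights, and differs from $1$. The affine map of $g$ therefore has a unique fixed point $D_0$.

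Locally on the plane, $D_\tau$ is a strictly monotone function of $e^{-\theta}\cos\alpha$. On each line where $\cos\alpha=0$, it is thus constant. Each such line is $g$-invariant, so the constant is $D_0$. Any other point can be joined to such a line by varying $\alpha$ so that $\cos\alpha$ is strictly monotone. Hence $u=D_\tau-D_0$ is real, and vanishes exactly where $\cos\alpha=0$.

The eigenvectors of $\tau A(g)$ are $(D_0,1)$ and $(1,0)$. In this basis the line $\mathbb C\cdot(D_\tau,1)$ is the graph of $u$. The number $\vartheta$ is real and nonzero. For large $j$ we have $0<\tau(\lambda_0)^j\vartheta^2<1$ for all $\tau$ of the first kind. Then $|\operatorname{tr}R|<2$, so $R$ has no real eigenvalue. The values $u,u'$ at $(\alpha,\theta)$ and $(\alpha+\pi/2,\theta)$ are real and not both zero. This proves (4.4).

*The second kind.* By $W$-equivariance, we may assume that the wall of the tube is wall $i$ of $\Delta$. Let $\xi_+$ and $\xi_-$ be its forward and backward endpoints. On the plane we have $\xi\ne\xi_-$, and $\xi=\xi_+$ exactly where $\cos\alpha=0$.

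The image of $g$ in $W$ is a nonzero power of $r_{i-1}r_{i+1}$. It is a translation of $\mathbf H$ of length $l\ge2\delta$, along the geodesic in the plane $\Pi=\operatorname{span}(e_{i-1},e_{i+1})$. The null lines of $\Pi$ are spanned by $\nu(\xi_\pm)$.

Put $\nu_+=\nu(\xi_+)$, and let $\nu_-$ be the negative multiple of $\nu(\xi_-)$ with $\langle\nu_+,\nu_-\rangle=1$. Take $Y_1=\nu_+\mathrm{Cl}$ and $Y_2=\nu_-\mathrm{Cl}$. Since $\sigma(g)=\pm a_l$, formula (3.2) gives $\vartheta^2=4\sinh^2(l/2)\ge12$. Hence $\operatorname{tr}R<-2$, and both eigenvalues of $R$ are negative.

For $\xi\ne\xi_-$ we have $\langle\nu(\xi),\nu_-\rangle>0$. After positive rescaling,
$$\nu(\xi)=\nu_++\eta-\tfrac12\langle\eta,\eta\rangle\nu_-,\qquad\eta\in\Pi^\perp .$$
For $z\in Y_1$ we have $\nu_+z=0$ and $\nu_+\nu_-z=z$. Also $\eta$ anticommutes with $\nu_\pm$. Multiplying out gives $\nu(\xi)(z-\nu_-\eta z)=0$. Thus $\nu(\xi)\mathrm{Cl}$ is the graph of
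$$u_\eta\colon z\mapsto-\nu_-\eta z .$$
This map depends linearly on $\eta$. It is invertible for $\eta\ne0$, because $\Pi^\perp$ is positive definite.

Let $\varphi$ be the sum of the coordinates with indices other than $i\pm1$. It vanishes on $\Pi$. By (3.1), $\varphi(\eta)=\varphi(\nu(\xi))\ge0$. Equality forces $\nu(\xi)\in\Pi$, and hence $\xi=\xi_+$ by injectivity of the boundary map.

Let $\eta,\eta'$ belong to $(\alpha,\theta)$ and $(\alpha+\pi/2,\theta)$. For $\zeta<0$ we obtain $\varphi(\eta-\zeta\eta')>0$. So $u_\eta-\zeta u_{\eta'}=u_{\eta-\zeta\eta'}$ is invertible, which is (4.4). ∎

### 4.5 Completing the proof

*Proof of Theorem 1.2.* Put the local system $L$ on both $P_+$ and $P_-$. Over each boundary torus, identify the fiber at $(\alpha+\pi/2,\theta)\in\partial P_-$ with the fiber at $(\alpha,\theta)\in\partial P_+$ by the corresponding $J$. This is well defined because $J$ commutes with the holonomy. We obtain local systems of lattices $L_0\subset L$ on $X$. By Propositions 4.2 and 4.3 and Lemma 2.3, parallel transport on $L\otimes\mathbb R$ is hyperbolic.

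Let $\pi\colon Q\to X$ be the flat bundle with fiber $(L\otimes\mathbb R)/L$. Let $M\subset Q$ be the subbundle with fiber $(L_0\otimes\mathbb R)/L_0$. Both are closed connected smooth manifolds. The horizontal lift $V$ of $v$ is smooth and tangent to $M$. Let $\Phi^t$ be its flow.

The horizontal and vertical distributions are invariant, so
$$TQ/\mathbb RV=\pi^*(TX/\mathbb Rv)\oplus\pi^*(L\otimes\mathbb R)$$
as linear flows. Both summands are hyperbolic. Hence $\Phi^t$ is Anosov.

Let $\gamma_+\subset P_+$ be the closed orbit $(x,y)=(0,\rho_0)$ in one of the tubes, and let $\gamma_-$ be its copy in $P_-$. The zero section lifts them to hyperbolic periodic orbits in $M$.

Over $\gamma_+$, the stable space of the holonomy on $L_0\otimes\mathbb C$ is $S\cap(L_0\otimes\mathbb C)$. By Proposition 4.2, this is zero in each summand of the first kind, and has half the dimension in each summand of the second kind. There is an embedding of the first kind, so the total stable dimension is less than $\frac12\operatorname{rank}L_0$.

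The holonomy over $\gamma_-$ is the inverse matrix. Its stable dimension is therefore greater than $\frac12\operatorname{rank}L_0$. The base contributes equally to both orbits, so their stable manifolds in $M$ have different dimensions. This is impossible for an Anosov flow on a connected manifold. ∎

## 5 Extension of results

Let $Q'\to X$ be the flat torus bundle associated with $L/L_0$, with its horizontal flow. The natural map $Q\to Q'$ is a smooth fiber bundle that intertwines the flows. The preimage of the zero section is $M$.

**Corollary 5.1 (A non-Anosov factor).** *A smooth quotient of an Anosov flow by an invariant fibration need not be Anosov.*

*Proof.* The stable dimension in $L\otimes\mathbb R$ is the same over $\gamma_+$ and $\gamma_-$, while in $L_0\otimes\mathbb R$ it is not. Hence it differs in the quotient, and the flow on the connected manifold $Q'$ is not Anosov. ∎

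Ambient hyperbolicity gives topological persistence of $M$. The next statement shows that it does not give the local uniqueness that normal hyperbolicity provides.

**Corollary 5.2 (Failure of uniqueness).** *Every neighborhood of $M$ contains a continuum of invariant topological submanifolds homeomorphic to $M$.*

*Proof.* Embeddings of the first kind are real, and the maps $J$ are $\mathcal O$-linear. So the summands of the first kind define a nonzero flat subbundle $E'$ of $(L/L_0)\otimes\mathbb R$ over $X$. For these summands, $S_\tau$ maps isomorphically to the quotient. Hence $E'$ contracts exponentially in forward time on $P_+$, and in backward time on $P_-$.

Take a nonzero continuous section of $E'$ over $\partial P_+$. Extend it along orbits by parallel transport, and by zero on $\Lambda_+\cup\Lambda_-$. Points near $\Lambda_\pm$ need a long time to reach the boundary, if they reach it at all. The extension $\varsigma$ is therefore continuous, and it is invariant.

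For small $\epsilon$, the sections $\epsilon\varsigma$ define distinct invariant sections of $Q'$. Their preimages in $Q$ are invariant. They are fiberwise translates of $M$, by $\epsilon$ times a continuous lift of $\varsigma$, and they converge to $M$ as $\epsilon\to0$. ∎

## Appendix A. The choice of weights

The symmetric choice $\lambda_i=s$ leads to $s+1/s=n-2$. Its conjugate $1/s$ violates Proposition 3.1. We avoid this by first choosing $s$ with a single small conjugate, and then correcting the equation with a sparse set of other weights.

*Proof of Proposition 3.1.* Let $k$ be a large even integer. The constants in $O(\cdot)$ are absolute. Put
$$n=k^4+1,\qquad N=2k^2,\qquad I=\{5,10,\dots,5k\}.$$
We take $\lambda_i=s$ for $i\notin I$, and $\lambda_{5j}=a_j$. Then
$$F(\lambda)=\frac{(n-2k)s}{(1+s)^2}+\sum_{j=1}^k\frac{s+a_j}{(1+s)(1+a_j)} .$$
Let $q(z)=\prod_j(z+a_j)$ and $B(x)=(1+x)^2-(n-2k)x-k(1+x)$. For positive $s$ and $a_j$, the equation $F(\lambda)=1$ is equivalent to the linear condition
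$$\mathcal L(q):=(1-s^2)\,q'(1)+B(s)\,q(1)=0. \tag{A.1}$$

*Step 1: the unit $s$.* Put
$$f(x)=B(x)+(1-x^2)\sum_{j=1}^k\frac1{1+x^j}.$$
We have $f(0)=1$, and all Taylor coefficients of $f(x)+nx$ are integers of size $O(k)$. Let $f_N$ be the Taylor polynomial of degree $N$, and put
$$p(x)=x^{k^3}-f_N(x).$$
This polynomial is monic with $p(0)=-1$, so its roots are units. On the closed unit disk,
$$p(x)=-1+nx+O(k^3|x|).$$
By Rouché's theorem, $p$ has exactly one root $s$ in that disk. Since $p(0)<0<p(2/n)$, we have $0<s<2/n$. Moreover,
$$|f(s)|\le s^{k^3}+O(k)\,s^{N+1}\le s^N. \tag{A.2}$$
Every other root $x$ satisfies $|x|^{k^3}\le2n|x|^N$. For large $k$ this gives
$$1<|x|^N\le1.01. \tag{A.3}$$

*Step 2: the polynomial $q$.* Let $q_0(z)=\prod_{j=1}^k(z+s^j)$, so that $\mathcal L(q_0)=q_0(1)f(s)$. With $h=k/2$, define
$$q(z)=q_0(z)+z^h\big(\alpha+\beta(z-1)\big),$$
where
$$\alpha=-s^Nq_0(1),\qquad \beta=-q_0'(1)-h\alpha-B(s)\,q_0(1)\,(1+s^2+\dots+s^{N-2}).$$
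We have $\mathcal L(z^h)=h(1-s^2)+B(s)$ and $\mathcal L(z^h(z-1))=1-s^2$. Substitution gives $\mathcal L(q)=0$.

The polynomial $q$ is monic over $\mathbb Z[s]$, and its constant term is a power of $s$. Its roots $-a_j$ are therefore units.

*Step 3: the roots of $q$.* We have $q_0(1)\le2$ and $B(s)=O(k)$. Thus $\alpha=O(s^N)$. From $\mathcal L(q)=0$ we get
$$(1-s^2)\beta=-q_0(1)f(s)-\alpha\,\mathcal L(z^h),$$
so $\beta=O(ks^N)$ by (A.2).

Consider the points $z_j=-s^{j+1/2}$ for $0\le j\le k$. At each of them, every factor of $q_0$ has modulus at least $s^{k+1}$. Hence
$$|q_0(z_j)|\ge s^{k(k+1)}>|q(z_j)-q_0(z_j)|.$$
The signs of $q_0(z_j)$ alternate, so those of $q(z_j)$ do too. All $a_j$ are thus real, with $0<a_j<\sqrt s<1/30$. By (A.1), $F(\lambda)=1$.

An embedding with $\tau s=s$ permutes the $a_j$, so it is of the first kind.

*Step 4: the other embeddings.* Suppose that $\tau s\ne s$. By (A.3), $0<\log|\tau s|<1/100$, and $1<|\tau s|^j\le1.01$ for $1\le j\le N$. The formulas for $\alpha$ and $\beta$ give
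$$|\tau\alpha|+|\tau\beta|=O(k^6)\,2.01^k .$$

For $|z|\ge9$ we have
$$\frac{|(\tau q_0)(z)|}{|z|^{h+1}}\ge\frac{(|z|-1.01)^k}{|z|^{h+1}}\ge\frac19\Big(\frac{7.99}3\Big)^k ,$$
since the middle expression increases with $|z|$. For $0<|z|\le1/9$ we have
$$\frac{|(\tau q_0)(z)|}{|z|^h}\ge\Big(\frac83\Big)^k .$$
For large $k$, both bounds exceed $2(|\tau\alpha|+|\tau\beta|)$. So $\tau q$ has no root in either region, and $1/9<|\tau a_j|<9$ for all $j$. Hence $\tau$ is of the second kind. ∎
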